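# Stable cusp blow-up for the free-surface Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the unforced two-dimensional Navier–Stokes equations with a stress-free surface can lose regularity in finite time. The surface forms a 3/2-cusp without touching itself. Its curvature grows like $(T-t)^{-2}$, and the vorticity and pressure grow like $(T-t)^{-1}$. This happens for an open set of data, at arbitrarily small Reynolds number. We obtain the same singularity along a circle for axisymmetric flows in bounded three-dimensional domains.

## 1. Introduction

A viscous incompressible fluid surrounded by vacuum, without surface tension, satisfies

$$\partial_tu+u\cdot\nabla u=\operatorname{div}\sigma,\quad \operatorname{div}u=0\ \text{ in }\Omega(t),\qquad \sigma n=0\ \text{ on }\partial\Omega(t).\tag{1.1}$$

Here $\sigma=2\nu e(u)-pI$, $e(u)=\frac12(\nabla u+\nabla u^T)$, and the boundary moves with the fluid. Call $(\Omega_0,u_0)$ *admissible* if $\Omega_0$ is a smooth bounded domain, $u_0\in C^\infty(\overline{\Omega}_0)$ is divergence free, and $e(u_0)n$ is normal to the boundary. We give admissible data the $C^\infty$ topology.

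### Previous results

Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [2] in two dimensions, and Coutand and Shkoller [1] in two and three, proved that the surface can touch itself in finite time. Giga and Gu [3] treat surface tension in all dimensions. In such a *splash* the curvature stays bounded and the flow stays regular. Only embeddedness fails.

The known mechanisms for an actual loss of regularity are three-dimensional. A spherical cavity can collapse at large Reynolds number (Zababakhin [4]). Interior blow-up with a smooth force was constructed by OpenAI; see Lei and Ren [5], who also report an announcement by Alpöge and Buckmaster for the unforced case. In the whole plane, solutions are globally regular. So are the boundaries of density patches in vacuum when the viscosity is constant [6], and interfaces with small viscosity contrast [7].

For Stokes flow, with inertia discarded, Howison and Richardson [8] found exact solutions in which a point sink draws a cusp into the surface. See also [9, 10] for viscous cusps.

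To my knowledge, no loss of regularity was known for (1.1) in the plane, and no curvature blow-up of a connected free surface was known for (1.1) in any dimension.

### New results

Let $D\subset\mathbb C$ be the unit disc and $f_c(\zeta)=\zeta-\zeta^2/2$. Its image $f_c(D)$ is a cardioid.

**Theorem 1.** *Let $\nu,M>0$. There is a nonempty open set of admissible planar data, with $\Omega_0$ simply connected and close to $f_c(D)$ and with $\|u_0\|_{L^\infty}+\|u_0\|_{H^1}<M$, whose maximal existence time $T$ is finite. The solution is smooth for $0<t<T$, and the following hold as $t\uparrow T$.*

1. *There are conformal maps $f(\cdot,t):D\to\Omega(t)$ converging in $C^3(\overline D)$ to an injective map on $\overline D$. The limiting boundary is a Jordan curve, regular except at one point. There it has a cusp pointing into the fluid, of the form $z_T+c_2s^2+c_3s^3+o(s^3)$ with $\operatorname{Im}(c_3\bar c_2)\ne0$.*
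2. *The maximal curvature is asymptotic to $c\,(T-t)^{-2}$ with $c>0$. Magnified by $(T-t)^{-2}$ about its tip, the surface converges to a parabola.*
3. *We have $|u|\le 2M$, while $\|\operatorname{curl}u(t)\|_{L^\infty}\asymp\|p(t)\|_{L^\infty}\asymp(T-t)^{-1}$.*

**Theorem 2.** *There are admissible data in $\mathbb R^3$, axisymmetric without swirl and with $\Omega_0$ a solid torus, whose meridional sections satisfy all conclusions of Theorem 1. These data form a nonempty open set in that symmetry class.*

### Method

The cusp forms when $a(t)=\min|f'|$ reaches zero. The difficulty is that compression of the surface amplifies short wrinkles at the nonintegrable rate $1/a$.

For Stokes flow without surface tension, the moments $\int_D\zeta^n|f'|^2$ are conserved (Cummings, Howison and King [11]; see also [12]). These moments encode the Bergman projection of $|f'|^2$. We derive an exact equation for that projection in the presence of inertia, and show that it controls $f$ in $C^3$ uniformly up to the cusp.

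The source in this equation is the acceleration. We estimate it by an energy argument in the style of Hoff [13], commuted with Möbius vector fields. That estimate loses only powers of $\log(1/a)$.

By rescaling time and velocity we take $\nu=1/2$. Implicit constants never depend on $a$. Unlabelled norms are in $L^2(D)$. We write $\partial,\bar\partial$ for the Wirtinger derivatives in $\zeta$, and a subscript $\theta$ for the angular derivative.

## 2. Weighted spaces

Fix $0<a<1/10$ and $\zeta_0\in\partial D$, and put
$$\rho=|\zeta-(1+a)\zeta_0|\asymp a+|\zeta-\zeta_0|,\qquad L=\log(1/a).$$
We use the three real vector fields
$$Z=\xi\partial+\bar\xi\bar\partial,\qquad \xi\in\{\,ia\zeta,\ \ \bar\zeta_0\zeta^2-\zeta_0,\ \ i\bar\zeta_0(\zeta-\zeta_0)^2\,\}.$$
They generate the Möbius group of $D$, so they are tangent to $\partial D$. They satisfy $\sum|\xi|\asymp\rho$. For words $Z^\alpha$ in these fields define
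$$\|w\|_{\mathsf T^k_\gamma}=\sum_{|\alpha|\le k}\|\rho^{-\gamma-1}Z^\alpha w\|,\qquad \|w\|_{\mathsf K^k_\gamma}=\|w\|_{\mathsf T^{k-1}_\gamma}+\|\nabla w\|_{\mathsf T^{k-1}_{\gamma-1}},$$
$$[w]_{k,\gamma}=\|\rho^{k-\gamma-1}\nabla^kw\|+\|w\|_{L^2(D/2)}.$$
The *order* $\gamma$ indicates size $\rho^\gamma$. For $\gamma\notin\mathbb Z$, let $\mathsf X^k_\gamma$ be the sum of $\mathsf K^k_\gamma$ and the polynomials in $\zeta,\bar\zeta$ of degree less than $\gamma$, with the infimum norm.

The following facts are immediate.

- $\mathsf K^k_\gamma\subset\mathsf T^k_\gamma$, and $Z$ maps $\mathsf K^k_\gamma$ to $\mathsf K^{k-1}_\gamma$.
- Lowering the order is free. Raising it by $s$ costs a factor $a^{-s}$.
- A *symbol of order $s$*, meaning a function whose $j$th derivatives are $O(\rho^{s-j})$, shifts the order of $\mathsf T$ and $\mathsf K$ by $s$.
- Polynomials of bounded degree and coefficients are bounded in every $\mathsf X^k_\gamma$.

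The Bergman projection and the Cauchy transform are
$$Bw(\zeta)=\frac1\pi\int_D\frac{w(\zeta')}{(1-\zeta\bar\zeta')^2},\qquad \mathcal Cw(\zeta)=\frac1\pi\int_D\frac{w(\zeta')}{\zeta-\zeta'}.$$
Both preserve polynomials. If $w=0$ on $\partial D$, then $w=\mathcal C\bar\partial w$, and $B(\bar h\,\partial w)=0$ for every holomorphic $h$.

**Lemma 3.**

*(a) We have $|w|\lesssim\rho^\gamma\|w\|_{\mathsf K^2_\gamma}$. With orders adding, $\mathsf K^2\cdot\mathsf K^1\subset\mathsf K^1$. For $k\ge2$, also $\mathsf K^k\cdot\mathsf T^{k-1}\subset\mathsf T^{k-1}$ and $\mathsf K^k\cdot\mathsf K^k\subset\mathsf K^k$.*

*(b) Let $\gamma<k$ be a noninteger. There is a polynomial $q$ of degree less than $\gamma$ such that*
$$\|q\|+\sum_{j\le k}\|\rho^{j-\gamma-1}\nabla^j(w-q)\|\lesssim[w]_{k,\gamma}.$$
*In particular $\|w\|_{\mathsf X^k_\gamma}\lesssim[w]_{k,\gamma}$. Moreover $\|w/\rho\|\lesssim L\|w\|_{H^1}$.*

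*(c) We have $[Bw]_{k,\gamma}\lesssim\|w\|_{\mathsf T^k_\gamma}$ for $-2<\gamma<k$, and $\|\mathcal Cw\|_{\mathsf X^{k+1}_{\gamma+1}}\lesssim\|w\|_{\mathsf T^k_\gamma}$ for noninteger $\gamma>-2$. The kernel $|1-\zeta\bar\zeta'|^{-2}$ defines a bounded operator on $L^2(\rho\,dA)$.*

*Proof.* Let $\rho_j=2^ja$ and $D_j=D\cap\{\rho_j/2<\rho<2\rho_j\}$, merging the last few sets. After rescaling, these are uniformly Lipschitz domains. Our norms are $\ell^2$ sums of rescaled local norms.

(a) Cover $D_j$ by boundedly many patches, on each of which one of the fields has size $\rho_j$. In rescaled flow-box coordinates this field is $\partial_y$, and the boundary, if present, is $x=0$. The one-dimensional Sobolev inequality gives, locally,
$$\mathsf K^2\subset L^\infty,\qquad\mathsf K^1\subset L^\infty_xL^2_y,\qquad\mathsf T^1\subset L^2_xL^\infty_y.$$
Thus $\mathsf K^2\cdot\mathsf T^0$ and $\mathsf K^1\cdot\mathsf T^1$ lie in $\mathsf T^0$. Leibniz's rule gives the rest.

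(b) Poincaré's inequality bounds the oscillation on each $D_j$ and the differences of consecutive means. Sum the resulting geometric series from the outside if $\gamma<0$, and from the inside if $\gamma>0$. This proves the case $k=1$, and we iterate. At $\gamma=0$ there are $O(L)$ means, each $O(L^{1/2}\|w\|_{H^1})$.

(c) Use a dyadic partition of unity to write $w=\sum w_j$, and let $c_j=\|w_j\|_{\mathsf T^k_\gamma}$. Integration by parts gives
$$(Z+\xi')B=B(Z+\xi'),\qquad Z\mathcal Cw=\mathcal C(Z+\overline{\xi'})w-\frac{\xi''}{2\pi}\int_D w.$$
The operators $B$ and $\nabla\mathcal C$ are bounded on $L^2$. Hence $w_j$ contributes $O(c_j)$ on $D_i$ when $|i-j|\le3$.

For $|i-j|>3$, differentiate the kernels and use $\|w_j\|_{L^1}\lesssim c_j\rho_j^{\gamma+2}$. If $i>j$, either operator contributes $O(c_j2^{-(i-j)(\gamma+2)})$. If $i<j$, then $B$ contributes $O(c_j2^{-(j-i)(k-\gamma)})$.

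From $\mathcal Cw_j$, for $j>3$, subtract its Taylor polynomial at $\zeta_0$ of degree less than $\gamma+1$. Because $\gamma\notin\mathbb Z$, the contribution of the remainder decays geometrically for $i<j$, and that of the polynomial decays geometrically for $i>j$. Summing proves both estimates.

The positive kernel is bounded on $L^2(D)$ by Schur's test, so the same argument applies to it with $k=0$ and $\gamma=-3/2$. ∎

We will also use this consequence of (a). If $w\in\mathsf X^k_\gamma$, with $k\ge2$ and $\gamma>0$, vanishes at $\zeta_0$, then its polynomial part may be taken to vanish there. Indeed, its value there is $O(a^\gamma)$, and such a constant is bounded in $\mathsf K^k_\gamma$.

## 3. Nearly cusped domains

Let $\eta$ be a small absolute constant. A holomorphic $f\in C^\infty(\overline D)$ with $f(0)=0$ is *nearly cusped* if
$$a:=\min_{\overline D}|f'|=|f'(\zeta_0)|\in(0,\eta],\qquad[f'-f_c']_{5,5/2}\le\eta.\tag{3.1}$$
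The weighted spaces are formed with this $a$ and this $\zeta_0\in\partial D$. Put $J=|f'|^2$.

Lemma 3 gives $\|f-f_c\|_{C^3}\lesssim\eta$ and $|f^{(4)}|\lesssim\eta\rho^{-1/2}$. So $f$ is bounded in $C^{3,1/2}$. Moreover $J|_{\partial D}$ has a unique, nondegenerate minimum, and $\zeta_0=1+O(\eta)$. By minimality, $\zeta_0f''(\zeta_0)/f'(\zeta_0)$ is real and negative. Hence the linear Taylor polynomial of $f'$ at $\zeta_0$ is
$$\ell=f''(\zeta_0)(\zeta-\zeta_*),\qquad\zeta_*=(1+\tilde a)\zeta_0,\qquad\tilde a=a/|f''(\zeta_0)|.$$
The remainder $g=f'-\ell$ vanishes to second order at $\zeta_0$, and Lemma 3(b) gives
$$\|g\|_{\mathsf X^5_{5/2}}+\|g\|_{\mathsf K^5_{3/2}}\lesssim\eta.$$
Thus $|f'|\asymp\rho$. Writing $f'=\ell(1+g/\ell)$, we see that $(f')^{\pm1}$ and their conjugates shift the order by $\pm1$ on $\mathsf K^k$ and $\mathsf T^{k-1}$, for $2\le k\le5$.

Splitting off polynomial parts gives the following rule.

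**(P)** Multiplication by $f'$, $g$ or their conjugates maps $\mathsf X^k_\gamma$ to $\mathsf X^k_{\gamma+1}$ if $\gamma\le3/2$. For $\gamma=5/2$ this holds on functions vanishing at $\zeta_0$. For $g$ and $\bar g$ the norm is $O(\eta)$.

In particular, $\||g|^2\|_{\mathsf X^5_{7/2}}\lesssim\eta^2$ and $\|J\|_{\mathsf X^5_{7/2}}\lesssim1$.

**Injectivity.** Let $\zeta_m$ be the midpoint of $\zeta,\zeta'\in\overline D$. Then
$$\frac{f(\zeta)-f(\zeta')}{\zeta-\zeta'}=f'(\zeta_m)+O(\eta|\zeta-\zeta'|^2),\qquad\rho(\zeta_m)\ge1-|\zeta_m|\ge\frac{|\zeta-\zeta'|^2}8.$$
Therefore
$$|f(\zeta)-f(\zeta')|\gtrsim\rho(\zeta_m)|\zeta-\zeta'|\gtrsim|\zeta-\zeta'|^3.\tag{3.2}$$
This will exclude a splash. We write $\Omega=f(D)$ and identify functions on $\Omega$ with their pullbacks to $D$.

**Lemma 4 (Korn).** *For planar vector fields, $\|w\|_{H^1(D)}\lesssim\|e(w)\|_{L^2(\Omega)}+\|w\|_{L^2(\Omega)}$.*

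*Proof.* The strain controls $\|\bar\partial w\|$ and $\|\rho\operatorname{Re}(\partial w/f')\|$. Write $w=\mathcal C\bar\partial w+h$ with $h$ holomorphic, and set $\Gamma=h'/f'$. Then $\|\rho\operatorname{Re}\Gamma\|$ is controlled. Interior estimates on Whitney discs give
$$\|\rho(1-|\zeta|)\Gamma'\|\lesssim\|\rho\operatorname{Re}\Gamma\|.$$
Along each radius, $\int_s^1\rho^2\le4(1-s)\rho(s)^2$. The one-dimensional Hardy inequality therefore gives $\|\rho(\Gamma-\Gamma(0))\|\lesssim\|\rho(1-|\zeta|)\Gamma'\|$. Finally, $|\Gamma(0)|\lesssim\|h\|_{L^2(D/2)}$. This bounds $\|\nabla w\|$, and Poincaré's inequality bounds $\|w\|$. ∎

**Lemma 5.** *Let $h$ be holomorphic, $k\in\{4,5\}$, and let $\gamma$ be a half-integer with $-\frac12\le\gamma<k-2$. Then*
$$[h]_{k,\gamma}\lesssim[B(\bar\ell h)]_{k,\gamma+1}.$$
*If $\gamma\le3/2$, the same holds with $f'$ in place of $\ell$.*

*Proof.* Write $h=(\zeta H)'$. On monomials one checks that $B(\bar\zeta h)=H'$. Put $\zeta^*=1/\bar\zeta_*\in D$. Up to a constant of modulus comparable to one, $B(\bar\ell h)$ then equals $q=((\zeta-\zeta^*)H)'$. Hence
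$$H(\zeta)=\int_0^1q(\zeta_s)\,ds,\qquad\zeta_s=\zeta^*+s(\zeta-\zeta^*).$$
In particular $\|H\|_\infty\lesssim[q]_{k,\gamma+1}$. Put $m=k-\gamma-2>0$. Since $\rho(\zeta)\lesssim\rho(\zeta_s)/s$,
$$\|\rho^mH^{(k)}\|\lesssim\int_0^1s^{k-m-1}ds\ \|\rho^mq^{(k)}\|\lesssim[q]_{k,\gamma+1}.$$
The identity $(\zeta-\zeta^*)H^{(k+1)}=q^{(k)}-(k+1)H^{(k)}$ bounds $\rho^{m+1}H^{(k+1)}$ in $L^2$ outside the disc $|\zeta-\zeta^*|<a/4$. Cauchy's estimates do so inside it. This bounds $[h]_{k,\gamma}$.

For the last claim, (P) and Lemma 3 give $[B(\bar gh)]_{k,\gamma+1}\lesssim\eta[h]_{k,\gamma}$, which we absorb. ∎

## 4. The equations at a fixed time

We treat both theorems together. Let $z=x_1+ix_2$ and $r=1+\kappa x_1$, where $0\le\kappa\le\kappa_0$. The case $\kappa=0$ is planar flow. For $\kappa>0$ we rotate $\Omega$ about the line $x_1=-1/\kappa$.

For a planar field $w$ let $\nabla_\kappa w=\operatorname{diag}(\nabla w,\kappa w_1/r)$, and let $e(w)$ be its symmetric part. Set $A=\nabla_\kappa u$ and $\sigma=e(u)-pI$. With $D_t=\partial_t+u\cdot\nabla$ and $F=D_tu$, system (1.1) reads
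$$\operatorname{tr}A=0,\qquad\int_\Omega(F\cdot w+\sigma:\nabla_\kappa w)\,r\,dx=0\quad\text{for all smooth }w.\tag{4.1}$$

In this section $(u,p,F)$ is any smooth solution of (4.1) on a nearly cusped domain. We fix a small absolute $\delta>0$ and then take $\kappa_0$ small. Powers of $r$ are bounded in $\mathsf X^5_{3/2}$.

### Complex form

Put $d=\operatorname{div}u=-\kappa u_1/r$ and $P=p-d/2$. The planar block $\sigma'$ of the stress acts by $\sigma'n=-Pn+u_{\bar z}\bar n$. Its divergence is
$$\widetilde F:=2\partial_{\bar z}(u_z-P)=F-\frac\kappa r\Big(e(u)e_1-\frac{\kappa u_1}re_1\Big).\tag{4.2}$$
Let $v=u\circ f$ and $G=\partial v-Pf'$. Then (4.2) and the stress-free condition become
$$\bar\partial G=S:=\tfrac12J\widetilde F\ \text{ in }D,\qquad v_\theta=i\zeta G\ \text{ on }\partial D.\tag{4.3}$$
The boundary condition is equivalent to $\bar\partial v=\zeta^2Pf'$. Also,
$$G/f'=d-p+\tfrac i2\operatorname{curl}u.\tag{4.4}$$

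On $\partial D$ there is a unique decomposition
$$v=\phi+bf_\theta,\qquad\phi\text{ holomorphic},\quad\phi(0)=0,\quad b\text{ real},\quad b(\zeta_0)=0.\tag{4.5}$$
Indeed, the negative Fourier modes of $b$ must be those of $v/f_\theta$. Extend $b$ harmonically and define
$$\dot J=2\operatorname{Re}(\bar f'\phi'),\qquad E=G-\phi'-b\,\partial f_\theta-b_\theta f'.$$
In the evolution, $\phi$ will be $f_t$. Differentiating (4.5) shows that $E=0$ on $\partial D$.

**Lemma 6 (moment identity).**
$$B(\dot J+bJ_\theta)=B\big(Jd-2i\zeta J\,\partial b+2i\operatorname{Im}(\bar f'E)\big).\tag{4.6}$$

*Proof.* Let $\Psi=\bar f'(\phi'+b\,\partial f_\theta)$, so that $2\operatorname{Re}\Psi=\dot J+bJ_\theta$. Since $v-\phi-bf_\theta$ vanishes on $\partial D$,
$$B(\bar f'\partial v)=B(\Psi+i\zeta J\,\partial b).$$
Since $P$ and $b_\theta$ are real,
$$\bar f'\partial v=\tfrac12Jd+i\operatorname{Im}(\bar f'G)=\tfrac12Jd+i\operatorname{Im}\Psi+i\operatorname{Im}(\bar f'E).$$
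Substitute the second identity into the first. ∎

**Proposition 7.** *Let $N=\|F\|_{\mathsf T^3_{-2}}+\|u\|_{L^2(\Omega)}$. Then*
$$[\phi']_{4,1/2}+\|G-\phi'\|_{\mathsf K^4_{1/2}}+\|b\|_\infty+\|v\|_{\mathsf X^5_{1-\delta}}+\|(A,p)\|_{\mathsf K^4_{-1-\delta}}\lesssim N,\tag{4.7}$$
$$[b]_{6,5/2}+[B(\dot J+bJ_\theta)]_{5,7/2}\lesssim\|F\|_{\mathsf K^4_0}+a^{-1/2-\delta}N.\tag{4.8}$$
*Moreover, $|G-G(\zeta_0)|\lesssim N\rho^{1/2}$ and $\|v\|_{C^{1,1/2}(\partial D)}\lesssim N$.*

*Proof.* Let $(k,\gamma)$ be $(4,\frac12)$ or $(5,\frac52)$, and set
$$N_k=\|\widetilde F\|_{\mathsf T^{k-1}_{\gamma-3}}+\|d\|_{\mathsf X^k_{\gamma-1}}+\|v\|_{L^2(\partial D)}.$$
Then $\|S\|_{\mathsf T^{k-1}_{\gamma-1}}\lesssim N_k$. We first show that
$$[b]_{k+1,\gamma}+\|E\|_{\mathsf X^k_\gamma}+[B(\dot J+bJ_\theta)]_{k,\gamma+1}\lesssim N_k.\tag{4.9}$$

*The function $b$.* By (4.5), $\zeta\bar v-\overline{\phi/\zeta}+ib\bar f'$ vanishes on $\partial D$. If $v_n$ are the Fourier coefficients of $v|_{\partial D}$, it follows that
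$$q:=B(\bar f'\partial b)=i\sum_{n\ge0}(n+1)\overline{v_{-n}}\,\zeta^n.$$
By (4.3) and Stokes' theorem, $nv_{-n}=-\frac1\pi\int_D\zeta^nS$. Hence $\zeta q'=-iB\bar S$ and $q(0)=i\bar v_0$. Lemma 3(c) gives $[q]_{k,\gamma}\lesssim N_k$, and Lemma 5 gives $[\partial b]_{k,\gamma-1}\lesssim N_k$. Since $b$ is real and vanishes at $\zeta_0$, the first bound in (4.9) follows.

*The function $E$.* We have $E=\mathcal C\bar\partial E$, where
$$\bar\partial E=S-\bar\partial b\,\partial f_\theta-f'\bar\partial b_\theta.$$
Here $\nabla b\in\mathsf X^k_{\gamma-1}$, $\nabla b_\theta\in\mathsf X^{k-1}_{\gamma-2}$ and $\partial f_\theta\in\mathsf X^4_{3/2}$. By Lemma 3(a) and (P), the last two terms are $O(N_k)$ in $\mathsf X^{k-1}_{\gamma-1}$. Lemma 3(c) gives the bound for $E$.

*The moments.* Multiplication by $J$ maps $\mathsf X^k_{\gamma-1}$ to $\mathsf X^k_{\gamma+1}$. Since $E(\zeta_0)=0$, rule (P) puts $\bar f'E$ in $\mathsf X^k_{\gamma+1}$. Now (4.6) and Lemma 3(c) complete (4.9).

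*Proof of (4.7).* Take $k=4$. Both $b$ and $E$ vanish at $\zeta_0$, so both are $O(N_4)$ in $\mathsf K^4_{1/2}$. This bounds $G-\phi'$. It also bounds $bJ_\theta$ in $\mathsf K^4_{3/2}$, whence $[B\dot J]_{4,3/2}\lesssim N_4$. Write
$$B\dot J=B(\bar f'\phi')+B(\ell\,\overline{\phi'})+B(g\,\overline{\phi'}).$$
The middle term is a linear polynomial, bounded by $\|\phi\|_{L^2(\partial D)}\lesssim N_4$. The last has norm $O(\eta[\phi']_{4,1/2})$. Lemma 5 gives $[\phi']_{4,1/2}\lesssim N_4$.

Thus $G$ is $O(N_4)$ in $\mathsf X^4_{1/2}\subset\mathsf K^4_{-\delta}$. The functions
$$\partial v=f'\big(d/2+i\operatorname{Im}(G/f')\big),\qquad Pf'=\partial v-G$$
are then $O(N_4)$ in $\mathsf K^4_{-\delta}$. The function $\bar\partial v-\zeta^2Pf'$ vanishes on $\partial D$, and its $\partial$-derivative is $O(N_4)$ in $\mathsf T^3_{-1-\delta}$. The conjugate of Lemma 3(c) bounds it in $\mathsf K^4_{-\delta}$. With Lemma 3(b), this proves (4.7) with $N_4$ in place of $N$.

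Testing (4.1) with $u$ and using Lemma 4 gives $\|v\|_{H^1(D)}\lesssim N$. By (4.2) and $d=-\kappa u_1/r$, we get $N_4\lesssim N+\kappa N_4$. Hence $N_4\lesssim N$.

*Proof of (4.8).* By (4.7), $\widetilde F-F$ is $O(N)$ in $\mathsf T^4_{-1-\delta}$, and $d$ is $O(N)$ in $\mathsf X^5_{1-\delta}$. Raising both orders by $\frac12+\delta$ bounds $N_5$ as required.

The final assertions follow from Lemma 3(a), which gives $|G-G(\zeta_0)|+|ZG|\lesssim N\rho^{1/2}$. In particular $|G_\theta|\lesssim N\rho^{-1/2}$ on $\partial D$. ∎

## 5. Formation of the cusp

We use the local existence theorem of Shibata [14, Theorem 2.4], with both exponents equal to 4.

*Let $\Omega_0\subset\mathbb R^n$, $n=2,3$, be bounded with $W^{7/4,4}$ boundary. Let $u_0\in W^{3/2,4}$ be divergence free with zero tangential stress. Then for some $\tau>0$ problem (1.1) has a unique solution whose Lagrangian velocity lies in*
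$$\mathbb E=W^{1,4}(0,\tau;L^4)\cap L^4(0,\tau;W^{2,4}).$$

Maximal solutions are understood in this class, with embedded boundary. Uniqueness preserves axisymmetry and the absence of swirl.

**Proposition 8.** *Let $0<\lambda\le1\le\Lambda$, and let $\epsilon$ be small depending on $\lambda,\Lambda$. Consider a solution that is smooth on its maximal interval $[0,T)$. Suppose that initially $\Omega=f(D)$, with $f$ conformal, $f(0)=0$, and*
$$\|f-f_c\|_{C^6}<\epsilon,\qquad\|u\|_{L^2(\Omega)}+\|F\|_{\mathsf T^3_{-2}}<\Lambda,\qquad|G(\zeta_0)+\lambda|<\lambda/10.\tag{H}$$
*Then $T\le2\epsilon/\lambda$ and $\int_0^T\|F\|_\infty dt\lesssim\epsilon^{1/4}$. Conclusions 1 and 2 of Theorem 1 hold, as do the rates in conclusion 3.*

From now on constants may depend on $\lambda$ and $\Lambda$.

Normalize the conformal maps by $f(0,t)=0$. The kinematic condition says that $v=f_t+bf_\theta$ on $\partial D$, with $b$ real. Precomposing $f$ with a rotation by the angle $\vartheta(t)$ subtracts $\dot\vartheta$ from $b$. We choose $\vartheta$ so that $b(\zeta_0)=0$. Then $\phi=f_t$ and $\dot J=J_t$.

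Put $\mathcal D=\|F\|_{\mathsf K^4_0}$. We work on the largest time interval on which the following hold:

- **(B1)** $f$ is nearly cusped;
- **(B2)** $|G(\zeta_0)+\lambda|\le\lambda/5$;
- **(B3)** $\|F(t)\|_{\mathsf T^3_{-2}}^2+\int_0^t\mathcal D^2\le a(t)^{-2\delta}$.

They hold strictly at $t=0$, and we shall improve each of them. The kinetic energy decreases, so $N\lesssim a^{-\delta}$. Write $X\preceq Y$ for $X\lesssim a^{-C\delta}Y$, where the $C$ in the exponent is a numerical constant. We take $\delta$ so small that all these exponents $C\delta$ are below $1/100$.

### Step 1. Motion of the tip

By (4.7), $f_t'(\zeta_0)=G(\zeta_0)+O(a^{1/2-\delta})$. At $\zeta_0$ we have $f'/|f'|=-\zeta_0f''/|f''|=1+O(\eta)$. Hence
$$\dot a=\operatorname{Re}\big(f_t'\,\bar f'/|f'|\big)(\zeta_0)\in[-2\lambda,-\lambda/2].\tag{5.1}$$
In particular $a\le\epsilon$. Differentiate $J_\theta(\zeta_0)=0$ in time. Since $J_{\theta\theta}(\zeta_0)\asymp1$ and $|f_t''(\zeta_0)|\preceq a^{-1/2}$, we get $|\dot\zeta_0|\lesssim1$.

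It follows that for $t\le t_1$,
$$\rho(t_1)\lesssim\rho(t),\tag{5.2}$$
and the fields $Z$ at time $t_1$ are bounded linear combinations of those at time $t$. If $a(t)\le2a(t_1)$, both statements also hold with the times exchanged.

The time interval on which $a\in[s/2,s]$ has length $O(s)$. We call such intervals *dyadic*. Applying Cauchy–Schwarz and (B3) on each of them gives
$$\int_0^t\big(a^{-1/2-C\delta}+a^{-C\delta}\mathcal D\big)\lesssim\epsilon^{1/4}.\tag{5.3}$$

### Step 2. Improvement of (B2)

On $\partial D$ we have $v_t=F-bv_\theta$, so $|v_t|\preceq1+\mathcal D$. During a dyadic interval, $v|_{\partial D}$ therefore changes by $\preceq a^{1/2}$ in the supremum norm. Its $C^{1,1/2}$ norm is $\preceq1$. By interpolation, $v_\theta=i\zeta G$ changes by $\preceq a^{1/6}$. Summing over dyadic intervals,
$$\|G(t_1)-G(t)\|_{L^\infty(\partial D)}\lesssim a(t)^{1/10}\qquad(t\le t_1).\tag{5.4}$$
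The point $\zeta_0$ moves by $O(\epsilon)$, and $G(\cdot,0)$ is bounded in $C^{1/2}(\partial D)$. So (B2) improves for small $\epsilon$.

### Step 3. Improvement of (B1)

Let $\Theta=\prod_{j=0}^4(-i\partial_\theta-j)$. It commutes with $B$ and equals $\zeta^5\partial^5$ on holomorphic functions. The function $Y=\Theta BJ$ satisfies
$$Y_t+bY_\theta=\Theta B(J_t+bJ_\theta)-B[\Theta,b]J_\theta-[B,b]\,\partial_\theta\Theta J.\tag{5.5}$$
Let $N'=\mathcal D+a^{-1/2-2\delta}$. We claim that each term on the right is $O(N')$ in $L^2(\rho\,dA)$.

For the first term this is (4.8).

For the second, (3.1), (4.8), Lemma 3(b) and Leibniz's rule give
$$|\nabla J|\lesssim\rho,\qquad\|J\|_{C^3}+\|\rho^{-1/2}\nabla^4J\|+\|\rho^{1/2}\nabla^5J\|\lesssim1,$$
$$\|b\|_{C^2}+\sum_{j=3}^5\|\rho^{j-7/2}\nabla^jb\|\lesssim N'.$$
The commutator $[\Theta,b]J_\theta$ is a combination of the products $\partial_\theta^jb\,\partial_\theta^lJ$ with $j,l\ge1$ and $j+l\le6$. Each is $O(N')$ in $L^2(\rho\,dA)$, and $B$ is bounded on that space.

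For the third, integrate by parts in $\theta$. Since $|\zeta-\zeta'|\le|1-\zeta\bar\zeta'|$, the kernel of $[B,b]\partial_\theta$ is bounded by $C\|\nabla b\|_\infty|1-\zeta\bar\zeta'|^{-2}$. Lemma 3(c) applies, and the claim follows.

Fix $t_1$ and let $\rho_1=\rho(t_1)$. Since $b(\zeta_0)=0$, (5.2) gives $|\partial_\theta(b\rho_1)|\lesssim N'\rho$. Also $\|\rho^{1/2}Y\|\lesssim1$. Multiplying (5.5) by $\rho_1\bar Y$, we obtain
$$\frac d{dt}\int_D\rho_1|Y|^2\lesssim N'.$$
Initially $\|Y\|\lesssim\epsilon$, because $B|f_c'|^2$ is linear. By (5.3),
$$\|\rho^{1/2}Y\|\lesssim\epsilon^{1/8}\quad\text{at time }t_1.$$

Now $BJ-B(\bar\ell g)-B|g|^2$ is a linear polynomial. Lemma 5 and (P) give, with an absolute constant,
$$[g]_{5,5/2}\le C\big(\|\rho^{1/2}Y\|+\eta^2+\|g\|\big).$$
Next, $\|f'-f_c'\|_\infty\lesssim\epsilon^{1/4}$, since $\|f_t'\|_\infty\preceq1$. By interpolation with the $C^3$ bound, $\|g\|\to0$ as $\epsilon\to0$. Therefore
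$$[f'-f_c']_{5,5/2}\le C\eta^2+o(1)<\eta/2.$$

### Step 4. Conclusion

Section 6 proves that
$$\|F(t)\|_{\mathsf T^3_{-2}}^2+\int_0^t\mathcal D^2\lesssim\big(\log(1/a(t))\big)^C.\tag{5.6}$$
As $a\le\epsilon$, this improves (B3). So (B1)–(B3) hold on $[0,T)$, and (5.1) gives $T\le2\epsilon/\lambda$. The bound on $\int\|F\|_\infty$ follows from (5.3).

Suppose that $a$ stayed bounded away from zero. By (3.2), the domains would converge in $C^3$ to a regular embedded domain. By (B3), $F\in L^\infty_tL^2\cap L^2_tH^1\subset L^4_tL^4$ on the planar sections. The standard $W^{2,4}$ estimate for the stationary Stokes traction problem would give $u\in L^4_tW^{2,4}$. The Lagrangian velocity would then belong to $\mathbb E$ up to time $T$, and the solution could be restarted from its trace there. This contradicts maximality. Hence $a\to0$.

Since $\|f_t'\|_\infty$ is integrable in time and $f$ is bounded in $C^{3,1/2}$, the maps converge in $C^3$ to a map $f_T$. It is injective by (3.2). Since $|f'|\asymp\rho$, its only critical point is $\zeta_T=\lim\zeta_0$. For the cardioid,
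$$f_c(e^{is})=\tfrac12+\tfrac12s^2+\tfrac i2s^3+O(s^4).$$
Thus $f_T(\zeta_Te^{is})$ has the stated expansion, with $c_2=\frac12+O(\eta)$ and $c_3=\frac i2+O(\eta)$.

By (5.1) and (5.4), $\dot a$ has a negative limit, so $a/(T-t)$ has a positive limit. The curvature is $|f'|^{-1}\operatorname{Re}(1+\zeta f''/f')$. Its maximal modulus is therefore asymptotic to $|f_T''(\zeta_T)|\,a^{-2}$.

For $\zeta=\zeta_0(1-\tilde as)\in\overline D$ with $s$ bounded,
$$f(\zeta)-f(\zeta_0)=f''(\zeta_0)\zeta_0^2\tilde a^2\big(s+\tfrac12s^2\big)+O(a^3),\qquad\frac G{f'}(\zeta)=\frac{G(\zeta_0)+o(1)}{f'(\zeta_0)(1+s)}.$$
The first formula, with (3.2), gives the parabola. In the second, $aG/f'$ converges to a nonconstant holomorphic function of $s$. So the real and imaginary parts of $G/f'$ both reach size $1/a$. Conversely,
$$|G/f'|\lesssim(1+a^{-\delta}\rho^{1/2})/\rho\lesssim1/a.$$
Since $u$, and hence $d$, is bounded, (4.4) gives the rates for pressure and vorticity. This proves Proposition 8, subject to (5.6).

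## 6. The acceleration estimate

We prove (5.6) under (B1)–(B3).

### The equation for $F$

On $D$, the material derivative is $D_t=\partial_t+W\cdot\nabla$, where $W=(v-f_t)/f'$. The numerator vanishes at $\zeta_0$, so (4.7) gives
$$\|W\|_{\mathsf K^4_0}+\|(A,\sigma)\|_{\mathsf K^4_{-1}}\preceq1.$$
Differentiate (4.1) along the flow, using $D_t\nabla_\kappa w=\nabla_\kappa D_tw-(\nabla_\kappa w)A$. We obtain $\operatorname{tr}\nabla_\kappa F=\operatorname{tr}A^2$ and
$$\int_\Omega\big(D_tF\cdot w+e(F):e(w)+Q:\nabla_\kappa w\big)\,r\,dx=0\quad\text{if }\operatorname{div}(rw)=0.\tag{6.1}$$
Here $Q=-\operatorname{sym}(A^2)-\sigma A^T$, and $\|Q\|_{\mathsf T^3_{-2}}\preceq1$.

To remove the divergence of $F$, define $F^\circ$ by
$$r\overline{F^\circ}=\tfrac12\,\mathcal C\big(\bar f'r\operatorname{tr}A^2\big).\tag{6.2}$$
Then $\operatorname{div}(rF^\circ)=r\operatorname{tr}A^2$. By Lemma 3(c), $\|F^\circ\|_{\mathsf K^4_{-2\delta}}\lesssim N^2$, so $\|F^\circ\|_{\mathsf K^4_0}\preceq1$. Next,
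$$\partial_t\operatorname{tr}A^2=2\operatorname{tr}(A\nabla_\kappa F)-2\operatorname{tr}A^3-W\cdot\nabla\operatorname{tr}A^2.$$
Hence the time derivative of the argument of $\mathcal C$ in (6.2) is $\preceq1+\mathcal D$ in $\mathsf T^3_{-2+\delta}$. It follows that $\|\partial_tF^\circ\|_{\mathsf T^3_{-2}}\preceq1+\mathcal D$. Integrating in time with (5.2) and (5.3), and using $N(0)<\Lambda$, we get
$$\|F^\circ(t)\|^2_{\mathsf T^3_{-2}}+\int_0^t\|F^\circ\|_{\mathsf K^4_0}^2\lesssim1.\tag{6.3}$$

For real $\varphi$ put
$$\mathsf j\varphi=\bar\partial\varphi/\bar f',\qquad U\varphi=r^{-1}\nabla_x^\perp(r^{1/2}\varphi)=ir^{-1/2}\Big(2\mathsf j\varphi+\frac{\kappa\varphi}{2r}\Big).$$
Write $F-F^\circ=U\chi$ with $\int_D\chi=0$. Then $D_tF=U\chi_t+R$, where
$$R=(\partial_tU)\chi+\partial_tF^\circ+W\cdot\nabla F.$$
On $D$ we have $\nabla(r^{1/2}\chi)=-ir\bar f'U\chi$. Poincaré's inequality therefore gives
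$$\sum_{|\alpha|\le3}\|Z^\alpha\chi\|_{H^1}\lesssim\|U\chi\|_{\mathsf T^3_{-2}}.\tag{6.4}$$
Thus $\chi$ and $\mathsf j\chi$ are $\preceq1+\mathcal D$ in $\mathsf T^3_{-1}$. Since $\|f_t'/f'\|_{\mathsf K^4_{-1}}\preceq1$, we conclude that $\|R\|_{\mathsf T^3_{-2}}\preceq1+\mathcal D$.

Taking $w=U\varphi$ in (6.1) gives
$$m(\chi_t,\varphi)+\mathfrak a(\chi,\varphi)=\mathfrak g(\varphi).\tag{6.5}$$
Here, with $\mathbf e=\frac12\nabla\log r$,
$$m(x,\varphi)=\int_D(\nabla x+x\mathbf e)\cdot(\nabla\varphi+\varphi\mathbf e)+\int_Dx\int_D\varphi,\qquad\mathfrak a(x,\varphi)=\int_DrJ\,e(Ux):e(U\varphi),$$
$$\mathfrak g(\varphi)=-\int_DrJ\big(R\cdot U\varphi+(Q+e(F^\circ)):\nabla_\kappa U\varphi\big).$$
The last term of $m$ vanishes for $x=\chi_t$. It makes $m$ coercive on $H=H^1(D)$. Define the time-dependent norm $\|\varphi\|_{\mathcal V}=\|\varphi\|_H+\|\mathsf j\varphi\|_{H^1}$. By Lemma 4,
$$\mathfrak a(x,x)\ge c\|x\|_{\mathcal V}^2-C\|x\|_H^2.$$

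### Commutation

Fix $t_1$. On all of $[0,t_1]$ use the fields $Z$ and the number $L$ belonging to time $t_1$. These fields commute with $\partial_t$.

For a bilinear form $c$ and the functional $\mathfrak g$, set
$$c^Z(x,\varphi)=-c(Zx,\varphi)-c(x,Z\varphi),\qquad\mathfrak g^Z(\varphi)=-\mathfrak g(Z\varphi).$$
Repeatedly replacing $\varphi$ by $-Z\varphi$ in (6.5), we find that $x_\alpha=Z^\alpha\chi$, for $|\alpha|\le3$, satisfies
$$m(\dot x_\alpha,\varphi)+\mathfrak a(x_\alpha,\varphi)=\mathfrak g^\alpha(\varphi)-\sum\big(m^\beta(\dot x_{\alpha'},\varphi)+\mathfrak a^\beta(x_{\alpha'},\varphi)\big).\tag{6.6}$$
The sum is finite, with $|\beta|\ge1$ and $|\alpha'|+|\beta|=|\alpha|$.

We have
$$\mathsf jZ=(Z+\varpi)\mathsf j,\qquad\varpi=\overline{\xi'+\xi f''/f'},\qquad\|\varpi\|_{\mathsf K^4_0}\lesssim L.\tag{6.7}$$
By Lemma 3(a,b), the functions $\varpi$, $Z\varpi$ and $Z^2\varpi$ are bounded by $L^C$, and they act on $H^1$ as multipliers of norm $\lesssim L^C$.

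Integration of $Z$ by parts produces no boundary term. By induction, $\mathfrak a^\beta$ is therefore a sum of integrals that are bilinear in $(x,c_1\mathsf jx)$, $(\varphi,c_2\mathsf j\varphi)$ and their first derivatives. Here $c_1,c_2$ are products of the multipliers just listed. The remaining coefficients contain at most three $Z$-derivatives of $f'/\bar f'$, $f'$ and $r$, so they are bounded. The same computation applies to $\mathfrak g^\alpha$. Thus
$$|\mathfrak a^\beta(x,\varphi)|\lesssim L^C\|x\|_{\mathcal V}\|\varphi\|_{\mathcal V},\qquad|\mathfrak g^\alpha(\varphi)|\preceq\|\varphi\|_{\mathcal V}+(1+\mathcal D)\|\varphi\|_H.\tag{6.8}$$
In the second bound we used that the multiplier losses at time $t$ are in fact powers of $\log(1/a(t))$, which $\preceq$ absorbs.

The Dirichlet integral is Möbius invariant, so it drops out of $m^\beta$. Hence
$$m^\beta(x,\varphi)=\int_D\big(\mathbf e_\beta\cdot\nabla(x\varphi)+e_\beta x\varphi\big)+\sum\int_Dqx\int_Dq'\varphi,\tag{6.9}$$
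where $q,q'$ are polynomials. The coefficients are bounded, and $\|\mathbf e_\beta\|_{W^{1,4}}\lesssim a^{-C}$. By (4.7), their time derivatives are $\preceq1$ in $L^4$. So $\partial_tm$ and $\partial_tm^\beta$ have norm $\preceq1$ on $H\times H$.

Put $\mathcal N_{-1}=1$ and
$$\mathcal N_n=1+\max_{|\alpha|\le n}\big(\|x_\alpha\|_{L^\infty(0,t_1;H)}+\|x_\alpha\|_{L^2(0,t_1;\mathcal V)}\big).$$

### The terms containing $\dot x_{\alpha'}$

We claim that for $|\alpha|=n$ and $t\le t_1$,
$$\Big|\int_0^tm^\beta(\dot x_{\alpha'},x_\alpha)\Big|\lesssim L^C\mathcal N_{n-1}\mathcal N_n.\tag{6.10}$$
The proof combines a crude bound with half a derivative in time.

*(i) The crude bound.* Given $\varphi\in H$, define $\psi$ by $m(\cdot,\psi)=m^\beta(\cdot,\varphi)$. By (6.9) this is a Neumann problem on the disc with $\varphi\mathbf e_\beta\in H^1$. Its $H^2$ regularity gives $\|\psi\|_{\mathcal V}\lesssim a^{-C}\|\varphi\|_H$. We evaluate $m^\beta(\dot x_{\alpha'},\varphi)=m(\dot x_{\alpha'},\psi)$ using (6.6). Induction on $|\alpha'|$ gives
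$$\|m^\beta(\dot x_{\alpha'},\cdot)\|_{L^2(0,t_1;H')}\lesssim a(t_1)^{-C}\mathcal N_{|\alpha'|}.$$

*(ii) Half a derivative.* Let $\Delta_hx=x(\cdot+h)-x$. For functions with values in $H$ or $H'$ put
$$\|x\|_*=\|x\|_{L^\infty(0,t_1)}+\sup_hh^{-1/2}\|\Delta_hx\|_{L^2(0,t_1-h)}.$$
We show that $\|x_\alpha\|_*\lesssim L^C\mathcal N_n$.

Let $y_\alpha=m(x_\alpha,\cdot)+\sum m^\beta(x_{\alpha'},\cdot)$. By (6.6), (6.8) and (5.3),
$$|\langle\dot y_\alpha,\varphi\rangle|\le k_1(t)\|\varphi\|_{\mathcal V}+k_2(t)\|\varphi\|_H,\qquad\|k_1\|_{L^2}+\|k_2\|_{L^1}\lesssim L^C\mathcal N_n.$$
Call $t$ good if $a(t+h)\ge a(t)/2$. The other times have measure $O(h)$, so they contribute $O(h\mathcal N_n^2)$ to $\|\Delta_hx_\alpha\|_{L^2}^2$.

For good $t$, the $\mathcal V$-norms on $[t,t+h]$ agree up to a factor $CL$. This follows from Lemma 3(b), because ratios of the functions $f'$ at those times are bounded with gradient $O(1/\rho)$. Hence
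$$\int_{\text{good}}|\langle\Delta_hy_\alpha,\Delta_hx_\alpha\rangle|\,dt\lesssim hL^C\mathcal N_n^2.$$
On the other hand, the forms change by $O(h^{1/2})$ in time $h$. So
$$\langle\Delta_hy_\alpha,\Delta_hx_\alpha\rangle\ge c\|\Delta_hx_\alpha\|_H^2-C\sum\|\Delta_hx_{\alpha'}\|_H^2-Ch\,\mathcal N_n^2.$$
Induction on $n$ proves (ii).

*(iii) A logarithmic inequality.* For $0<h<1/2$,
$$\Big|\int_0^t\langle\dot y,x\rangle\Big|\lesssim\big(\log(1/h)\,\|y\|_*+h^{1/2}\|\dot y\|_{L^2}\big)\|x\|_*.$$
To prove this, extend $x$ by zero and $y$ by constants outside $[0,t]$. By Plancherel's theorem, for $j\ge0$,
$$\|\widehat{\dot y}\|_{L^2(|\tau|\le2^{j+1})}\lesssim2^{j/2}\|y\|_*,\qquad\|\hat x\|_{L^2(|\tau|\ge2^j)}\lesssim2^{-j/2}\|x\|_*.$$
The range $|\tau|\le1$ and each dyadic block below $1/h$ contribute $O(\|y\|_*\|x\|_*)$. Higher frequencies give the last term.

Apply (iii) with $y=m^\beta(x_{\alpha'},\cdot)$, $x=x_\alpha$, and $h$ a large fixed power of $a(t_1)$. With (i), (ii) and the bound on $\partial_tm^\beta$, this proves (6.10).

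### The energy estimate

Take $\varphi=x_\alpha$ in (6.6) and integrate in time. The initial values are $O(1)$ by (H), (6.3) and (6.4). Using (5.3), (6.8) and (6.10), we obtain
$$\mathcal N_n^2\lesssim1+\epsilon^{1/4}\mathcal N_n^2+L^C\mathcal N_{n-1}\mathcal N_n\qquad(0\le n\le3).$$
Hence $\mathcal N_3\lesssim L^C$.

By (6.7) and Lemma 3(b), this bounds $\|U\chi(t_1)\|_{\mathsf T^3_{-2}}$ by $L^C$. It also bounds $\int\|U\chi\|^2_{\mathsf K^4_0}$ over the dyadic interval ending at $t_1$, where the frozen and current fields are equivalent. The time $t_1$ is arbitrary, and $O(L)$ dyadic intervals precede it. Summing over them and adding (6.3) proves (5.6). This completes the proof of Proposition 8. ∎

## 7. Initial data and proof of the theorems

### Construction of the data

Take $f=\zeta-c\zeta^2/2$ with $c<1$ close to 1. Then $a=1-c$ and $\zeta_0=1$. All bounds in this construction are uniform in $c$. Define
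$$\phi'=-\frac{c+2\zeta}{c+2},\qquad\phi(0)=0,\qquad\Gamma=\phi'/f',\qquad\hat\zeta=1/\bar\zeta,$$
$$v^0=\tfrac12\Big(\phi(\zeta)+\phi(\hat\zeta)-\big(f(\zeta)-f(\hat\zeta)\big)\overline{\Gamma(\zeta)}\Big),\qquad p^0=-\operatorname{Re}\Gamma.$$
For $\zeta\ne0$ we have $\partial v^0=if'\operatorname{Im}\Gamma$. So the field is divergence free, and its function $G$ equals $\phi'$. On $\partial D$ we have $v^0=\phi$. By (4.3), this is a planar stress-free Stokes flow away from the origin, with $G(1)=-1$.

Its flux is $2\operatorname{Re}\int_D\bar f'\phi'=0$, so it has a single-valued stream function. Cut off the stream function and the pressure in $\frac14\le|\zeta|\le\frac12$. We obtain a smooth planar solution $(u^0,p^0,F^0)$ of (4.1), with $F^0$ uniformly smooth and supported in $|\zeta|\le\frac12$. Since $f(\zeta)-f(\hat\zeta)$ is a symbol of order 2 on $|\zeta|\ge\frac14$, the field $u^0$ is a constant plus a symbol of order 1.

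For $0\le\kappa\le\kappa_0$, let $u$ be the Lax–Milgram solution of $\operatorname{div}(ru)=0$ and
$$\int_\Omega\big(u\cdot w+e(u):e(w)\big)r=\int_\Omega(u^0-F^0)\cdot w\,r\qquad\text{whenever }\operatorname{div}(rw)=0.$$
When $\kappa=0$ it equals $u^0$. By elliptic regularity, $u$ is smooth and solves (4.1) with some pressure and with $F^1=u-u^0+F^0$ in place of $F$. Its $L^2(\Omega)$ norm is $O(1)$.

Integration by parts gives $\|v\|_{\mathsf T^3_{-2}}\le s\|v\|_{\mathsf T^4_{-2}}+C_s\|u\|_{L^2(\Omega)}$ for every $s>0$. Inserting this into (4.7) and absorbing, we find that $\|F^1\|_{\mathsf T^3_{-2}}$ and all the norms in (4.7) are $O(1)$.

Test the two problems with $w=u-u^0/r$ and $rw$ respectively, and subtract. Lemma 4 gives $\|u-u^0\|_{H^1(D)}\lesssim\kappa$. Interpolate with the $C^{1,1/2}(\partial D)$ bound. After decreasing $\kappa_0$, independently of $c$, we obtain
$$|G(1)+1|<1/20.$$

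Take the admissible datum $u_0=\lambda u$. Its initial acceleration is $F_0=\lambda F^1-\nabla\pi$, where $\pi$ vanishes on the boundary and is determined by $\operatorname{div}(rF_0)=\operatorname{div}(rF^\circ)$. Here $F^\circ$ is formed from $u_0$ by (6.2). On the disc this reads
$$\int_Dr\,\nabla\pi\cdot\nabla\varphi=\int_Dr\,\big(\bar f'(\lambda F^1-F^\circ)\big)\cdot\nabla\varphi\qquad(\varphi\in H^1_0).$$
The fields $Z$ preserve zero boundary values. Commuting them with this equation gives $\|\nabla\pi\|_{\mathsf T^3_{-1}}\lesssim1$. Hence $\|F_0\|_{\mathsf T^3_{-2}}\lesssim1$.

So the last two conditions of (H) hold with an absolute $\Lambda$, and $\|u_0\|_{L^\infty}+\|u_0\|_{H^1}\lesssim\lambda$. Choose $\lambda$ according to $M$, then $\epsilon$, and then $c$ so close to 1 that the first condition of (H) holds. These strict inequalities persist for nearby admissible data in the same symmetry class.

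### Smoothness and the initial time

Admissible data satisfy only one compatibility condition, so the solution need not be smooth at $t=0$. The next lemma lets us start slightly later. Its proof uses the standard parameter trick [15].

**Lemma 9.** *For admissible data the solution is smooth for $0<t<T$. If the data satisfy (H), then (H) also holds along a sequence of times $t_n\downarrow0$.*

*Proof.* The Lagrangian velocity $V$ is constructed in [14] by contraction. The linear estimate used there [14, Theorem 3.2] bounds the $\mathbb E$-norm of a solution with zero initial data by three quantities:

- the force in $L^4_tL^4$;
- $\partial_t\mathbf g$ in $L^4_tL^4$, where the prescribed divergence is $\operatorname{div}\mathbf g$;
- the divergence and an extension of the traction in $L^4_tW^{1,4}\cap W^{1,4}_tW^{-1,4}$.

The contraction time is bounded below on compact subsets of $[0,T)$. It therefore suffices to prove smoothness on one such interval and then restart.

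The Lagrangian equations are smooth in the unknowns, the initial labelling and the viscosity. Relabel the particles by flows of smooth vector fields tangent to $\partial\Omega_0$, and dilate time. By the implicit function theorem and uniqueness, the solution depends smoothly on these parameters. So all derivatives of $V$ along tangent fields and $t\partial_t$ lie in $\mathbb E$.

In particular, the boundary and its velocity are smooth for $t>0$, and continuous in $C^\infty$ down to $t=0$. Each $D_t^ku$ solves a stationary Stokes traction problem whose sources are $D_t^{k+1}u$ and products involving lower material derivatives. Elliptic regularity and induction give smoothness for $t>0$.

Let $p_0$ be the initial pressure. The pair $(u_0+tF_0,p_0)$ solves the Lagrangian system with smooth errors. These are $O(t)$ in the force and traction, and $O(t^2)$ in the divergence. On $(0,\tau)$, extend the traction error into a boundary layer of width $\sqrt\tau$. The errors then have norm $O(\tau^{3/8})$, so the contraction estimate gives
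$$\|V_t-F_0\|_{L^4((0,\tau)\times\Omega_0)}\lesssim\tau^{3/8}.$$
Interpolate with the bounds for tangential derivatives of high order. The tangential derivatives of $V_t-F_0$ of order at most three then have norm $o(\tau^{1/4})$. Hence they tend to zero in $L^4(\Omega_0)$ along some sequence $t_n\downarrow0$.

The change between Lagrangian and conformal coordinates preserves the boundary, and it converges in $C^1$ together with all its tangential derivatives. So every quantity in (H) converges along $t_n$ to its initial value. ∎

Apply Proposition 8 from time $t_n$, for large $n$. Since $F=D_tu$, the bound $\int\|F\|_\infty dt\lesssim\epsilon^{1/4}$ gives $|u|\le2M$ when $\epsilon$ is small. Taking $\kappa=0$ proves Theorem 1. Taking any $0<\kappa\le\kappa_0$ proves Theorem 2. ∎
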